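\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}

\def\ot{\otimes}
\def\ra{\rightarrow}
\def\e{\varepsilon}
\def\one{\mathbf 1}
\def\CC{\mathcal C}
\def\DD{\mathcal D}
\def\EE{\mathcal E}
\def\SSS{\mathcal S}
\def\VV{\mathcal V}
\def\TT{\mathcal T}
\def\id{{\rm id}}
\def\Hom{{\rm Hom}}
\def\End{{\rm End}}
\def\ev{{\rm ev}}
\def\coev{{\rm coev}}
\def\tr{{\rm tr}}
\def\ch{{\rm ch}}
\def\Gr{{\rm Gr}}
\def\sVec{{\rm sVec}}
\def\FP{{\rm FPdim}}
\def\top{{\rm top}}


\begin{document}
\title[Tensor products over quasitriangular Hopf algebras]
{Non-negligible summands of tensor products over quasitriangular Hopf algebras, and Hennings invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}. 16T05, 17B37, 18M15, 18M20, 57K31}
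\keywords{indecomposable module, tensor product, semisimplification, small quantum group, Hennings invariant}
\begin{abstract}
We study tensor products of indecomposable objects, modulo negligible summands, in an arbitrary braided
finite tensor category. We prove that the semisimplification is generated by its symmetric center and the
simple objects of the original category, and that it admits a braided tensor functor to a fusion category.
In characteristic zero, we deduce that the Hennings invariant of any non-semisimple pointed factorizable ribbon Hopf algebra
is a Reshetikhin--Turaev invariant multiplied by a power of the order of the first homology group.
For small quantum groups of all types, the fusion category and the exponent are determined.
\end{abstract}
\maketitle

\section{\bf Introduction}\label{s1}

A basic problem about a Hopf algebra is to find the indecomposable summands of the tensor product of two
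indecomposable modules. The answer is recorded in the Green ring. For a quasitriangular Hopf algebra this ring is
commutative, and its structure is closely tied to the invariants of links and 3-manifolds which the algebra defines.

Complete answers are rare. Cibils \cite{Cib} treated the generalized Taft algebras, and Kondo and Saito \cite{KS} the
restricted quantum group of $\mathfrak{sl}_2$. Drinfeld doubles of generalized Taft algebras were studied by Erdmann,
Green, Snashall and Taillefer \cite{EGST}. Chen, Mohammed and Sun \cite{CMS} gave all the decomposition rules for the
Drinfeld doubles of Taft algebras, and the Green rings were then computed in \cite{SMLC}. Each of these works starts from a list
of the indecomposable modules. In higher rank the small quantum groups are wild \cite{FW}, and no such list is available.

One way around wildness, going back to Benson and Carlson \cite{BC}, is to discard the negligible summands, those of
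quantum dimension zero. What remains is a semisimple tensor category, the semisimplification \cite{BW, EO2}, which usually
has infinitely many simple objects. In the symmetric case its structure is known. It comes from a supergroup in
characteristic zero, by Deligne's theorem \cite{De}, and from a group scheme in the Verlinde category ${\rm Ver}_p$ in characteristic $p$, by
a theorem of Coulembier, Etingof and Ostrik \cite{CEO}. Other monoidal functors out of finite symmetric categories have
recently been studied in \cite{CF, Sh}. We know of no comparable theorem in the braided case.

The rules in \cite{CMS} suggest one. Modulo negligible summands, the tensor products over a Taft double
are governed by finitely many simple modules together with the syzygies of the trivial module, and these syzygies braid
trivially with everything (see Section \ref{s23}). We ask whether every quasitriangular Hopf algebra behaves in this way.

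We show that it does, in every characteristic and for every braided finite tensor category $\CC$. Each non-negligible
indecomposable object is a summand of $E\ot X$, where $X$ is simple and $E$ lies in the symmetric center of the
semisimplification (Theorem \ref{main1}). The semisimplification therefore has a braided tensor functor to a braided
{\it fusion} category $\VV$ (Theorem \ref{main2}). For a small quantum group, it is the product of the Verlinde category and the
representation category of a supergroup (Theorem \ref{uq1}).

This has a consequence in topology. Hennings \cite{He} and Lyubashenko \cite{Ly} attached an invariant $\tau_\CC$ of closed
3-manifolds to a non-semisimple modular category $\CC$, and one would like to know whether it contains more information than the semisimple
Reshetikhin--Turaev invariants. Following work of Kerler \cite{Ke}, it was expressed through the latter for $\mathfrak{sl}_2$
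in \cite{CKS, CYZ}; symplectic fermions are treated in \cite{BGR}. In characteristic zero we prove that, for a fixed integer $d\geq1$,
$$\tau_\CC(M)=|H_1(M;\mathbb Z)|^{d}\,\tau_\VV(M)$$
for all rational homology spheres $M$ (Theorem \ref{main3}); on the other manifolds $\tau_\CC$ vanishes. The proof
requires that Hopf links distinguish the principal block of $\CC$ from the other blocks. We verify this for all factorizable ribbon Hopf algebras
whose coradical is a subalgebra, in particular for the pointed ones. We do not know whether it is automatic. For $u_q(\mathfrak g)$,
the invariant $\tau_\VV$ is the projective Witten--Reshetikhin--Turaev invariant and $d$ is the number of positive roots (Theorem \ref{uq2}).

Our method is to apply the semisimplification functor to Lyubashenko's coend. The result is a Hopf algebra of finite length which coacts
on an infinite category. Coends and semisimple quotients were compared earlier by Kerler \cite{Ke} and Virelizier \cite{Vi}, and
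the construction of $\VV$ is modeled on the modularization of Brugui\`eres \cite{Br} and M\"uger \cite{Mu}.

Section \ref{s2} collects the facts we need on semisimplification and coends. In Section \ref{s3}, we describe the non-negligible
indecomposable objects. In Section \ref{s4}, we construct $\VV$ and apply it to tensor powers and to small quantum groups.
Section \ref{s5} deals with 3-manifolds.

\section{\bf Preliminaries}\label{s2}

The base field $k$ is algebraically closed, and of arbitrary characteristic until Section \ref{s42}. Our terminology is that of \cite{EGNO}.
We fix a braided finite tensor category $\CC$ with braiding $c$, for example the category of finite dimensional modules over a finite dimensional
quasitriangular Hopf algebra. We write $\Gr(\CC)$ for its Grothendieck algebra over $k$. The duality morphisms are
$\ev_X:X^*\ot X\ra\one$ and $\coev_X:\one\ra X\ot X^*$. Left and right duals are isomorphic, since $\CC$ is braided.

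\subsection{Semisimplification}\label{s21}
~~

For $h\in\End(X)$, put $\tr(h)=\ev_X\, c_{X,X^*}(h\ot\id)\,\coev_X$. This trace is additive on exact sequences, so it vanishes on
nilpotent endomorphisms. A morphism $f:X\ra Y$ is {\it negligible} if $\tr(gf)=0$ for all $g:Y\ra X$. Equivalently,
$(f\ot\id)\coev_X:\one\ra Y\ot X^*$ is not a split monomorphism. From this description and the braiding, one sees that the negligible morphisms
form a tensor ideal. Let
$$\pi:\CC\ra\DD$$
be the quotient by this ideal. As in \cite{BW, EO2}, $\DD$ is a semisimple braided tensor category. Its simple objects are the
indecomposable objects $X$ of $\CC$ with $\tr(\id_X)\neq0$, and the other indecomposables, called negligible, become zero.
If $\CC$ is ribbon, the negligible indecomposables are those of quantum dimension zero. The functor $\pi$ is braided monoidal, full and surjective on objects, but not exact.

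An object $X$ of a braided category is {\it transparent} if $c_{Y,X}c_{X,Y}=\id$ for all $Y$. The transparent objects form the symmetric center.
Let $\EE$ be the symmetric center of $\DD$. The length of $X^{\ot n}$ in $\DD$ is at most its length in $\CC$, so it grows at most exponentially.
Thus the next theorem applies to $\EE$. Put $\SSS=\sVec$ if ${\rm char}\,k=0$, and $\SSS={\rm Ver}_p$ if ${\rm char}\,k=p$. In both cases $\SSS$ is a
symmetric fusion category.

\begin{theorem}[\cite{De, Co, CEO}]\label{deligne}
A semisimple symmetric tensor category in which the lengths of the tensor powers of each object grow at most exponentially has a symmetric tensor
functor to $\SSS$.
\end{theorem}

We fix such a functor $f:\EE\ra\SSS$. In characteristic zero it identifies $\EE$ with ${\rm Rep}(G,\epsilon)$, the representations of an affine supergroup
scheme $G$ on which a given element $\epsilon$ acts as the parity.

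\subsection{The coend}\label{s22}
~~

Let $L=\int^{X}X^*\ot X$ be the coend of $\CC$, with universal morphisms $i_X:X^*\ot X\ra L$. Put
$\rho_X=(\id\ot i_X)(\coev_X\ot\id):X\ra X\ot L$. The following facts can be found in \cite{Ly, KL, TV, Shi}.

(L1) $L$ is a Hopf algebra in $\CC$, with structure maps $m,\eta,\Delta,\e,S$. The $\rho_X$ are coactions, natural in $X$. We have $\rho_\one=\eta$, and $\rho_{X\ot Y}$
is the tensor product of $\rho_X$ and $\rho_Y$. The coaction $\rho_L$ is the adjoint coaction of $L$ on itself.

(L2) There is a form $\omega:L\ot L\ra\one$ with
$$\omega(i_X\ot i_Y)=(\ev_X\ot\ev_Y)(\id\ot c_{Y^*,X}c_{X,Y^*}\ot\id).$$
It is a Hopf pairing: $\omega(\eta\ot\id)=\e=\omega(\id\ot\eta)$ and
$$\omega(ab,x)=\omega(b,x_1)\omega(a,x_2),\qquad \omega(a,xy)=\omega(a_2,x)\omega(a_1,y).$$
Here and below, formulas with elements abbreviate identities between morphisms.

(L3) The map $z\mapsto(\id\ot z)\rho$ identifies the convolution algebra $\Hom(L,\one)$ with the commutative algebra $\End(\id_\CC)$. Its primitive idempotents
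correspond to the blocks of $\CC$. Every $z\in\Hom(L,\one)$ satisfies $(z\ot\id)\Delta=(\id\ot z)\Delta$.

(L4) The morphism $\chi_X=i_X\,c_{X,X^*}\coev_X:\one\ra L$ is a partial trace of $\rho_X$. Like the trace, it is additive on exact sequences.

We also use two facts about an arbitrary Hopf algebra $B$ in a braided tensor category. First, by \cite{BKLT, KL}, there are an invertible object $K$ and morphisms
$\lambda:B\ra K$ and $\Lambda_B:K\ra B$ with
\begin{equation}\label{int}
(\id\ot\lambda)\Delta=\eta\ot\lambda,\qquad m(\id\ot\Lambda_B)=\e\ot\Lambda_B,\qquad\lambda\Lambda_B=\id_K,
\end{equation}
and the pairing $\lambda m$ is nondegenerate. Second, every subbialgebra $B'$ of $B$ is a Hopf subalgebra. Indeed, the inclusion is invertible in the
finite dimensional convolution algebra $\Hom(B',B)$, hence in its subalgebra $\Hom(B',B')$.

\subsection{Drinfeld doubles of Taft algebras}\label{s23}
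~~

We use the notation of \cite{CMS} for the double of the Taft algebra of dimension $n^2$, $n>2$. By the rules given there, the band modules and the projective modules are
negligible. The remaining indecomposables are the syzygies $\Omega^sV(l,r)$ of the simple modules, with $s\in\mathbb Z$, $1\leq l<n$ and $r\in\mathbb Z_n$. In $\DD$ we have
$$\Omega^sV(l,r)\ot\Omega^{s'}V(l',r')\cong\bigoplus_{i=\max\{0,\,l+l'-n\}}^{\min\{l,l'\}-1}\Omega^{s+s'}V(l+l'-1-2i,r+r'+i).$$
The modules $\Omega^sV(1,0)$ are the shifts of the unit in the stable category, so they lie in $\EE$. Hence every simple object of $\DD$ is the product of a transparent
object and a simple module. Fusion categories arising from this example are studied in \cite{BR, La}.

\section{\bf Non-negligible indecomposable objects}\label{s3}

In this section, we prove that $\DD$ is generated by $\EE$ and the simple objects of $\CC$. We find a Hopf algebra of finite length coacting on all of $\DD$, and
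show that its integral detects a subcategory of $\EE$.

Let $H=\pi(L)$, a Hopf algebra in $\DD$. We keep the symbols $i_X,\rho_X,\omega,\chi_X$ for their images under $\pi$. Since $\pi$ is full, the coactions
$\rho_X:X\ra X\ot H$ are natural for all morphisms of $\DD$. Let $B_X\subseteq H$ be the image of $i_X$, and put
$$B=\sum_{X\in\DD}B_X\subseteq H.$$
As $H$ has finite length, $B$ is the sum of finitely many $B_X$ with $X$ simple. Let $\EE_0\subseteq\DD$ consist of the objects $X$ with trivial coaction $\rho_X=\id\ot\eta$.

\begin{lemma}\label{l31}
$B$ is a Hopf subalgebra of $H$, and $\EE_0$ is a tensor subcategory of $\EE$.
\end{lemma}

\begin{proof}
By (L1), $B_\one$ is the image of $\eta$, $m(B_X\ot B_Y)=B_{X\ot Y}$, and $\Delta(B_X)\subseteq B_X\ot B_X$. So $B$ is a subbialgebra, and hence a Hopf subalgebra.
Trivial comodules are closed under sums, summands, tensor products and duals. If $X\in\EE_0$, then $i_X=\eta\,\ev_X$, so
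$\omega(i_X\ot i_Y)=\ev_X\ot\ev_Y$ for all $Y$. By (L2), $X$ is transparent.
\end{proof}

\begin{lemma}\label{l32}
For this $B$, we may take $K=\one$ and $\lambda\eta=1$ in \eqref{int}. Then $t_X=(\id\ot\lambda)\rho_X$ is the projection of $X$ onto its largest summand in $\EE_0$.
\end{lemma}

\begin{proof}
To begin with, $t_X$ is a morphism $X\ra X\ot K$, natural in $X$. By \eqref{int},
$$(\rho_X\ot\id_K)t_X=(\id\ot(\id\ot\lambda)\Delta)\rho_X=(\id\ot\eta\ot\id_K)t_X.$$
Suppose that $X$ is simple and $t_X\neq0$. Then $t_X$ is an isomorphism, because $X\ot K$ is simple. So the displayed identity gives $X\in\EE_0$.
Such an $X$ exists, since $\lambda$ is nonzero on some $B_X$. For $X\in\EE_0$ we have $t_X=\id_X\ot\lambda\eta$. Thus $\lambda\eta:\one\ra K$ is nonzero, and we can normalize it to be the identity.
Now $t_X=\id$ on the simple objects of $\EE_0$, and $t_X=0$ on all other simple objects.
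\end{proof}

\begin{theorem}\label{main1}
Let $\TT$ be a family of objects of $\CC$ whose classes span $\Gr(\CC)$. Then every simple object of $\DD$ is a summand of $E\ot\pi(T)$ for some $T\in\TT$ and some simple $E\in\EE_0$.

In particular, every non-negligible indecomposable object of $\CC$ is a direct summand of $E\ot T$, where $T$ is a simple object of $\CC$, and $E$ is an indecomposable object of $\CC$
with $\pi(E)$ transparent.
\end{theorem}

\begin{proof}
For a simple object $Y$ of $\DD$, the space $\Hom(\one,Y^*\ot Y)$ is spanned by $c_{Y,Y^*}\coev_Y$. Now $B$ is a quotient of a finite sum of such objects $Y^*\ot Y$, and $\DD$ is semisimple.
Hence $\Hom(\one,B)$ is spanned by the $\chi_Y$. By (L4), applied in $\CC$, it is also spanned by the $\chi_{T^*}$ with $T\in\TT$. So $\Lambda_B$ is a linear combination of these.

Let $X$ be simple in $\DD$. By \eqref{int},
$$\lambda m(i_X\ot\Lambda_B)=\e\, i_X=\ev_X\neq0.$$
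Therefore $\lambda$ is nonzero on $m(B_X\ot B_{T^*})=B_{X\ot T^*}$ for some $T\in\TT$. This means that $t_{X\ot T^*}\neq0$. By Lemma \ref{l32}, $X\ot\pi(T)^*$ has a simple summand $E\in\EE_0$.
By duality, $X$ is a summand of $E\ot\pi(T)$.

For the last statement, take for $\TT$ the simple objects of $\CC$, and note that $\pi$ preserves the multiplicity of each non-negligible indecomposable summand.
\end{proof}

\section{\bf The fusion category of a braided finite tensor category}\label{s4}

In this section, we apply the functor $f$ to the transparent part of $\DD$. By Theorem \ref{main1}, only finitely many indecomposable objects survive. We show that they
form a fusion category, and then give two applications.

\subsection{Construction of the fusion category}\label{s41}
~~

Semisimplicity will follow from the next lemma. Its proof adapts the Frobenius--Perron argument of \cite[Theorem 2.5]{EO1}.

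\begin{lemma}\label{l41}
Let $\VV$ be a $k$-linear, additive, idempotent complete, rigid monoidal category with finite dimensional morphism spaces, finitely many indecomposable objects and $\End(\one)=k$.
Assume that composition $\Hom(X,\one)\times\Hom(\one,X)\ra k$ is a perfect pairing for all $X$. Then $\VV$ is semisimple.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the category of linear functors from $\VV^{op}$ to finite dimensional vector spaces. It is a finite abelian category, and $\VV$ is its subcategory of projective objects.
The rule $(X\cdot N)(Y)=N(X^*\ot Y)$ extends $X\ot-$ to an exact endofunctor of $\mathcal A$. This functor has exact adjoints on both sides, so it preserves projectives and injectives.
By assumption, $\Hom(\one,Y)=\Hom(Y,\one)=0$ for indecomposable $Y\not\cong\one$. Hence $\one$ is simple, projective and injective in $\mathcal A$. It follows that every
$X=X\cdot\one$ in $\VV$ is injective.

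Let $Z$ be the sum of the indecomposable objects of $\VV$, and let $N\in\mathcal A$ be simple. Choose $X$ with $N(X^*)\neq0$. Then $\one$ is a summand of $X\cdot N$, so each $Y\in\VV$ is a summand of $(Y\ot X)\cdot N$.
Thus $Z\cdot N$ has every indecomposable projective as a summand. In particular, $Z$ acts on the Grothendieck group of $\mathcal A$ by a matrix with positive entries. So there are $r>0$ and a function $w$,
additive on exact sequences and positive on nonzero objects, with $w(Z\cdot N)=rw(N)$ for all $N\in\mathcal A$.

Let $w'(N)=w(N/P)$, where $P$ is a maximal projective summand of $N$. Since projective subquotients split off, $w'$ is subadditive on exact sequences. For simple $N$ we have $w'(Z\cdot N)<rw(N)$.
Hence there is $r'<r$ with $w'(Z\cdot N)\leq r'w(N)$ for all $N$. As $Z$ preserves projectives, even $w'(Z\cdot N)\leq r'w'(N)$.

On the other hand, $w(Z^{\ot n})=r^nw(\one)$. So $Z^{\ot n}$ has at least $Cr^n$ indecomposable summands, for a constant $C>0$. For each of them, say $Y$, a nonzero coevaluation map shows that $\one$ is a summand of $Z\ot Y$.
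Therefore
$$Cr^nw'(N)\leq w'(Z^{\ot(n+1)}\cdot N)\leq (r')^{n+1}w'(N)$$
for all $n$. This forces $w'(N)=0$, so every object of $\mathcal A$ is projective.
\end{proof}

\begin{theorem}\label{main2}
There are a braided fusion category $\VV$ with symmetric center $\SSS$, and a braided tensor functor $\Phi:\DD\ra\VV$, with the following properties.\\
$(1)$ $\Phi$ restricts to $f$ on $\EE$. If $X\in\DD$ is simple and $X\notin\EE$, then $\Phi(X)$ has no summand in $\SSS$.\\
$(2)$ Every simple object of $\VV$ is a summand of $U\ot\Phi\pi(T)$, with $U$ simple in $\SSS$ and $T$ simple in $\CC$.
\end{theorem}

\begin{proof}
Put $\DD'=\DD\boxtimes\SSS$ and $\EE'=\EE\boxtimes\SSS$. Let $f':\EE'\ra\SSS$ be the symmetric tensor functor $E\boxtimes U\mapsto f(E)\ot U$.
The functor $E\mapsto\Hom(f'(E),\one)$ on $\EE'$ is represented by a commutative algebra $O$ in the ind-completion of $\EE'$. Consider the free $O$-modules $X\ot O$ with $X\in\DD'$.
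Since $O$ is commutative and transparent, they form a rigid braided category, with
$$\Hom_O(X\ot O,Y\ot O)=\Hom(X,Y\ot O).$$
Let $\VV$ be its idempotent completion, and let $\Phi(X)=X\ot O$ for $X\in\DD'$. By the choice of $O$, the functor $f'$ identifies the full subcategory $\Phi(\EE')$ with $\SSS$.

Write $X\in\DD'$ as $X_0\oplus X_1$, where $X_0\in\EE'$ and $X_1$ has no summand in $\EE'$. Then $\Phi(X_0)\in\SSS$, while there are no nonzero morphisms, in either direction, between $\Phi(X_1)$ and objects of $\SSS$.
This proves (1). It also shows that the spaces $\Hom(\Phi X,\one)$ and $\Hom(\one,\Phi X)$ are finite dimensional and perfectly paired. The same then holds for summands of $\Phi X$, and by rigidity all morphism spaces
of $\VV$ are finite dimensional.

By Theorem \ref{main1} and the Krull--Schmidt theorem, every indecomposable object of $\VV$ is a summand of one of the finitely many objects listed in (2). So Lemma \ref{l41} applies, and $\VV$ is a fusion category.

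The subcategory $\SSS$ is transparent. Conversely, let $Z\in\VV$ be simple and transparent. It is a summand of $\Phi(X)$ for some simple $X\in\DD'$. The corresponding idempotent is a nonzero morphism
$g:X\ra X\ot O$, which is a monomorphism as $X$ is simple. Transparency of $Z$ gives $(\id_Y\ot g)(c_{X,Y}c_{Y,X}-\id)=0$ for all $Y\in\DD'$. Hence $X\in\EE'$ and $Z\in\SSS$.
\end{proof}

\subsection{Tensor powers}\label{s42}
~~

From now on, ${\rm char}\,k=0$. For $X\in\CC$, let $b_n(X)$ be the number of non-negligible indecomposable summands of $X^{\ot n}$, counted with multiplicity.
For finite groups in positive characteristic, the growth rate of this number was determined in \cite{CEO}.

\begin{corollary}\label{c43}
Put $\delta(X)=\FP(\Phi\pi X)$. There are $C,a>0$, depending on $X$, such that
$$Cn^{-a}\delta(X)^n\leq b_n(X)\leq\delta(X)^n\quad\mbox{for all }n\geq1.$$
Thus $\lim b_n(X)^{1/n}$ is a cyclotomic integer, and it defines a ring homomorphism on the Green ring.
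\end{corollary}

\begin{proof}
Nonzero objects of $\VV$ have Frobenius--Perron dimension at least $1$, which gives the upper bound. Let $Y$ be the image in $\DD$ of the sum of the simple objects of $\CC$.
By Theorem \ref{main1}, $\pi(X)\ot Y$ is a summand of $W\ot Y$ for some $W\in\EE$. As $\one$ is a summand of $Y$, the object $\pi(X)^{\ot n}$ is a summand of $W^{\ot n}\ot Y$.
So each of its simple summands $Z$ occurs in $\mathbb S_\mu(W)\ot Y$, for the Schur functor of some partition $\mu$ of $n$.
By the Cauchy formula, the total dimension of $\mathbb S_\mu(fW)$ is at most that of ${\rm Sym}^n(fW\ot fW^*)$. Hence $\FP(\Phi Z)$ is bounded by a polynomial in $n$, and the lower bound follows.
Frobenius--Perron dimensions in fusion categories are cyclotomic integers by \cite{ENO}.
\end{proof}

\subsection{Small quantum groups}\label{s43}
~~

Let $k=\mathbb C$, and let $\mathfrak g$ be a simple Lie algebra with root lattice $Q$ and $N$ positive roots. Short roots have square length $2$. Let $\ell$ be an odd integer, greater than the Coxeter number,
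prime to the determinant of the Cartan matrix, and prime to $3$ in type $G_2$. Let $q$ be a primitive $\ell$-th root of unity. The small quantum group $u=u_q(\mathfrak g)$ is a pointed factorizable ribbon Hopf algebra \cite{Ly}.

Let $\TT$ be the category of tilting modules with weights in $Q$ over Lusztig's quantum group $U$. Its quotient $\VV_0$ by the negligible tilting modules is a modular fusion category, the Verlinde category \cite{An, Le}.
The simple objects of $\VV_0$ are the simple modules $T(\mu)$ with $\mu\in Q$ in the fundamental alcove. Denote its fusion coefficients by $N_{\mu\mu'}^\nu$.

\begin{theorem}\label{uq1}
For $\CC={\rm mod}\,u$, there are braided equivalences $\DD\simeq\VV_0\boxtimes{\rm Rep}(G,\epsilon)$ and $\VV\simeq\VV_0\boxtimes\sVec$.
Thus the indecomposable $u$-modules of nonzero quantum dimension can be labeled $M(\mu,E)$, with $\mu$ as above and $E$ simple in ${\rm Rep}(G,\epsilon)$, so that modulo negligible summands
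$$M(\mu,E)\ot M(\mu',E')\cong\bigoplus_{\nu,F}N_{\mu\mu'}^\nu\,[E\ot E':F]\;M(\nu,F).$$
\end{theorem}

\begin{proof}
Restriction $\TT\ra\CC$ is a ribbon functor. Let $T$ be a negligible tilting module. Through the quantum Frobenius map, $\End_u(T)$ is a finite dimensional $\mathfrak g$-module, and the quantum trace is an invariant linear form on it.
This form vanishes on the invariants $\End_U(T)$, so it is zero by complete reducibility. Hence restriction induces a ribbon functor $\VV_0\ra\DD$. It is fully faithful, since the $T(\mu)$ in the alcove remain simple and pairwise non-isomorphic over $u$.

Since $\ell$ is prime to the index of $Q$ in the weight lattice, Lusztig's tensor product theorem shows that a nonzero multiple of each simple $u$-module is the restriction of a simple $U$-module with weights in $Q$.
So the classes of the objects of $\TT$ span $\Gr(\CC)$. By Theorem \ref{main1}, every simple object of $\DD$ is a summand of some $E\ot T(\mu)$, with $E\in\EE$ and $\mu$ in the alcove.
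As $\VV_0$ is modular, its only simple object in $\EE$ is $\one$. Therefore
\begin{align*}
\Hom(E\ot T(\mu),E'\ot T(\mu'))&\cong\Hom(E'^*\ot E,\,T(\mu')\ot T(\mu)^*)\\
&\cong\Hom(E,E')\ot\Hom(T(\mu),T(\mu')).
\end{align*}
This gives $\DD\simeq\VV_0\boxtimes\EE$. The description of $\VV$ follows from its construction.
\end{proof}

\section{\bf Invariants of 3-manifolds}\label{s5}

In this section, ${\rm char}\,k=0$ and $\CC$ is a non-semisimple modular category. That is, $\CC$ is ribbon with twist $\theta$, and $\omega$ is nondegenerate. The invariant $\tau_\CC$ is computed from the Hopf algebra $L$,
so it can equally be computed from $H=\pi(L)$. We split $H$ into $B$ and an exterior algebra. The first factor gives $\tau_\VV$, and the second gives a power of the determinant of the linking matrix.

\subsection{Separated categories}\label{s51}
~~

Let $\ch_X=i_X\,c_{X,X^*}(\theta_X\ot\id)\coev_X$ be the character of $X$. It defines an algebra map $\ch:\Gr(\CC)\ra\Hom(\one,L)$ with $\e\,\ch_X=\dim X$.
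The forms $\omega(\ch_X\ot\id)$ and $\omega(\id\ot\ch_X)$ are equal, because both correspond under (L3) to encircling a strand by the same loop colored with $X$.
This operator acts on a simple object $Y$ by a scalar $h_Y(X)$. Each $h_Y$ is an algebra map $\Gr(\CC)\ra k$ depending only on the block of $Y$, and $h_\one=\dim$.

We call $\CC$ {\it separated} if $h_Y\neq h_\one$ for all simple objects $Y$ outside the block of $\one$.

\begin{proposition}\label{p51}
Let $A$ be a finite dimensional factorizable ribbon Hopf algebra whose coradical $A_0$ is a subalgebra. Then ${\rm mod}\,A$ is separated.
\end{proposition}

\begin{proof}
The algebra $\Hom(\one,L)$ is the subalgebra of $A^*$ consisting of the forms $\varphi(g\,\cdot)$, where $\varphi$ is a trace on $A$ and $g$ is a fixed pivotal grouplike element.
The image of $\ch$ is obtained by taking for $\varphi$ a linear combination of characters of modules. The Drinfeld map is an algebra isomorphism from $\Hom(\one,L)$ to the center of $A$.
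So it suffices to prove that $\Hom(\one,L)$ is the sum of its nilradical and the image of $\ch$.

Given a trace $\varphi$, choose a linear combination $\varphi'$ of irreducible characters which agrees with $\varphi$ on the primitive idempotents of $A$, and hence on all idempotents.
The coradical is a cosemisimple Hopf algebra, so it is semisimple \cite{LR}. It is therefore spanned by idempotents, and it contains $g$. Thus $(\varphi-\varphi')(g\,\cdot)$ vanishes on $A_0$.
This means that it lies in the Jacobson radical of $A^*$.
\end{proof}

\subsection{Decomposition of the coend}\label{s52}
~~

Assume that $\CC$ is separated. Then there is $x\in\Gr(\CC)$ such that $\omega(\ch_x\ot\id)$ is the idempotent of the block of $\one$. In particular, $\dim x=1$. In $\DD$, put
$$e=\pi(\ch_x):\one\ra B,\qquad\kappa=\omega(e\ot\id)=\omega(\id\ot e):H\ra\one.$$
The algebra $\Hom(H,\one)$ is a quotient of $\Hom(L,\one)$, and $\kappa\eta=\e e=1$. So $\kappa$ is a primitive idempotent of it. Let $H_0$ be the image of the idempotent
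$$P=(\kappa\ot\id)\Delta=(\id\ot\kappa)\Delta\in\End(H).$$
Then $H_0$ is a subcoalgebra, and $\Hom(H_0,\one)\cong\kappa\,\Hom(H,\one)$ is a local algebra.

\begin{lemma}\label{l52}
We have $\kappa|_B=\lambda$ and $\EE_0=\EE$. The pairing $\omega$ is nondegenerate on $B$, and $be=eb=\e(b)e$ for $b\in B$.
\end{lemma}

\begin{proof}
For $X$ simple in $\DD$, the action $z\mapsto(\id\ot z)\rho_X$ is a character $\xi_X$ of $\Hom(H,\one)$. If $X\in\EE$, then encircling by $x$ multiplies by $\dim x$, so $\xi_X(\kappa)=1$.
Suppose that $\xi_X(\kappa)=1$. Since $\kappa$ is primitive, $\xi_X=\xi_\one$. Evaluating on an extension of $\lambda$ to $H$, we get $t_X=\id$, so $X\in\EE_0$ by Lemma \ref{l32}.
As $\EE_0\subseteq\EE$, the conditions $X\in\EE$, $\xi_X(\kappa)=1$ and $X\in\EE_0$ are equivalent. So $\kappa$ and $\lambda$ act in the same way on all objects, and therefore agree on $B$.

For $a,b\in B$ we now have $\lambda(ab)=\omega(e,ab)=\omega(e_2,a)\omega(e_1,b)$. Since $\lambda m$ is nondegenerate, so is $\omega$ on $B$.
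By \eqref{int} and (L3), $(\lambda\ot\id)\Delta=(\id\ot\lambda)\Delta=\eta\lambda$ on $B$. Hence, for $a,b\in B$,
$$\omega(be,a)=\lambda(a_1)\omega(b,a_2)=\e(b)\lambda(a)=\omega(\e(b)e,a).$$
Thus $be=\e(b)e$, and the other equality is obtained in the same way.
\end{proof}

\begin{proposition}\label{p53}
$(1)$ $H_0$ is a Hopf subalgebra of $H$, and $m:H_0\ot B\ra H$ is an isomorphism.\\
$(2)$ $\omega$ equals $\e\ot\e$ on $B\ot H_0$ and on $H_0\ot B$.\\
$(3)$ $H_0\in\EE$, and $f(H_0)$ is the exterior algebra on a purely odd space $W$ of primitive elements.
\end{proposition}

\begin{proof}
(1) By Lemma \ref{l52}, there is a unique $\psi:H\ra B$ with $\omega(b,\psi h)=\omega(b,h)$ for $b\in B$. It is a Hopf algebra morphism, because $\omega$ is a Hopf pairing. Moreover, $\psi|_B=\id$ and $\lambda\psi=\kappa$.
So $P=(\id\ot\lambda\psi)\Delta$ is the projection onto the coinvariants of the coaction $(\id\ot\psi)\Delta$. By the structure theorem for Hopf algebras with a projection \cite{BD}, the coinvariants form a subalgebra and
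$m:H_0\ot B\ra H$ is an isomorphism. Being also a subcoalgebra, $H_0$ is a Hopf subalgebra.

(2) On coinvariants $\psi=\eta\e$, which gives the claim on $B\ot H_0$. For $h\in H_0$ and $b\in B$, we have
$$\omega(h,b)=\omega(Ph,b)=\omega(h_1,e)\omega(h_2,b)=\omega(h,be)=\e(b)\kappa(h)=\e(b)\e(h).$$

(3) By (L1), $\rho_H$ is the adjoint coaction, so it maps $H_0$ into $H_0\ot H_0$. By the definition of $B$, it also maps $H_0$ into $H_0\ot B$. But $H_0\cap B=P(B)$ is the unit subobject, since $P|_B=\eta\lambda$.
Hence $H_0\in\EE_0$, and the adjoint coaction of $H_0$ on itself is trivial. In a symmetric category, this says that $H_0$ is cocommutative.

Let $R=H_0^*$, a commutative algebra in $\EE$. Let $I$ be the stable power of its augmentation ideal. Then $R=I\oplus{\rm Ann}(I)$, as one checks after applying $f$, where $R$ becomes a product of local superalgebras.
This decomposition gives an idempotent in the local algebra $\Hom(\one,R)$. Hence $I=0$, and $f(H_0)$ is a connected cocommutative Hopf superalgebra. By the Milnor--Moore theorem, it is the enveloping algebra of its primitive elements.
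These are all odd, as $f(H_0)$ is finite dimensional.
\end{proof}

Since $\EE=\EE_0$, the twist is the identity on $\EE$. Give $\sVec$ the identity twist. Then the algebra $O$ of Theorem \ref{main2} has trivial twist, so $\VV$ is a ribbon category and $\Phi$ is a ribbon functor.

\subsection{Factorization of the invariant}\label{s53}
~~

We recall the definition of $\tau_\CC$. Let $\theta_\pm:L\ra\one$ correspond to $\theta^{\pm1}$ under (L3). A framed link with $s$ components is the closure of a bottom tangle $T$, that is, a tangle of $s$ arcs whose endpoints are consecutive pairs on the bottom line.
By the universal property of $L$, it defines a form $\phi_T:L^{\ot s}\ra\one$. We need the following properties \cite{Ly, BV, TV}.

(T1) $\phi_T(\ch_{X_1}\ot\cdots\ot\ch_{X_s})$ is the invariant of the link colored by $X_1,\dots,X_s$. Moreover, $\phi_T\,m^{\ot s}=\phi_{T'}$ for a bottom tangle $T'$ in which each arc is doubled.

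(T2) $\phi_T$ is a composite of tensor products of $\id$, $\Delta$, $\e$, $S^{\pm1}$, $c^{\pm1}$, $\omega$ and $\theta_\pm$. The formula depends only on $T$, and it holds in every ribbon category with a coend.

Property (T2) is the encoding of tangles by Hopf diagrams, due to Brugui\`eres and Virelizier \cite{BV}. Note that $m$ does not occur in it.

The coend has a two-sided integral $\Lambda:\one\ra L$ with $\theta_\pm\Lambda\neq0$, and $\e\Lambda=0$ since $\CC$ is not semisimple \cite{Ly, KL}. Let $M$ be obtained by surgery on the closure of $T$.
Let $(a_{ij})$ be the linking matrix, with $\sigma_+$ positive and $\sigma_-$ negative eigenvalues. Then
$$\tau_\CC(M)=(\theta_+\Lambda)^{-\sigma_+}(\theta_-\Lambda)^{-\sigma_-}\phi_T(\Lambda^{\ot s}).$$
For a Hopf algebra, this is the Hennings invariant \cite{Ke, Vi}. The Reshetikhin--Turaev invariant $\tau_\VV$ is given by the same formula in $\VV$, with $\Lambda$ replaced by the character of
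$J=\sum_Z(\dim Z)[Z]$. Here $Z$ runs over the simple objects of $\VV$.

\begin{lemma}\label{l54}
The invariant in $\VV$ of the closure of $T$, with all components colored by $J$, equals $(\dim J)^s\phi_T(e^{\ot s})$. Moreover, $\dim J\neq0$.
\end{lemma}

\begin{proof}
Let $B$ coact trivially on $\sVec$. Since $\EE=\EE_0$, it coacts trivially on $O$. So the coactions of $\Phi(B)$ are natural for all morphisms of $\VV$, and they extend to summands.
This gives a Hopf algebra morphism $\gamma$ from the coend of $\VV$ to $\Phi(B)$. It preserves $\omega$ and $\theta_\pm$, since these are determined by the braiding and the twist. By (T2), it preserves every $\phi_T$.

Write $x$ as a linear combination of simple objects, and let $y\in\Gr(\VV)$ be the same combination of their images under $\Phi\pi$. Then $\gamma\,\ch_y=\Phi(e)$ and $yJ=(\dim y)J=J$. By Lemma \ref{l52},
$$\gamma\,\ch_J=\Phi(e)\cdot\gamma\,\ch_J=(\dim J)\,\Phi(e).$$
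Now apply (T1). The number $\dim J$ is the global dimension of $\VV$, which is nonzero in characteristic zero \cite{ENO}.
\end{proof}

\begin{lemma}\label{l55}
We have $\pi(\Lambda)=\Lambda_0e$ for a nonzero integral $\Lambda_0:\one\ra H_0$, and
$$\phi_T(\Lambda^{\ot s})=\phi_T(\Lambda_0^{\ot s})\,\phi_T(e^{\ot s}).$$
Moreover, $\dim W=2d$ with $d\geq1$, and $\phi_T(\Lambda_0^{\ot s})=\upsilon^s\det(a_{ij})^d$, where $\upsilon=\theta_+\Lambda_0\neq0$.
\end{lemma}

\begin{proof}
The functor $\pi$ preserves scalars, so $\pi(\Lambda)\neq0$ and we may compute in $\DD$. We have $\pi(\Lambda)=\pi(\Lambda)e$. By Lemma \ref{l52} and Proposition \ref{p53}(1), right multiplication by $e$ maps $H_0$ isomorphically onto $He$.
So $\pi(\Lambda)=\Lambda_0e$ for a unique $\Lambda_0:\one\ra H_0$, and $\Lambda_0$ is a left integral of $H_0$.

Restrict $\phi_{T'}=\phi_T\,m^{\ot s}$ to $(H_0\ot B)^{\ot s}$, and write it as in (T2). Since $m$ does not occur, every wire of the diagram carries either $H_0$ or $B$. Crossings between wires of different kinds can be changed, as $H_0$ is transparent.
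Pairings between them are counits, by Proposition \ref{p53}(2). Hence the restriction is the product of a form on $H_0^{\ot s}$ and a form on $B^{\ot s}$. Inserting units into the other arguments shows that both are restrictions of $\phi_T$.
This proves the product formula. The unknot with framing $1$ now gives $\upsilon\neq0$.

Next apply $f$. Regard the dual of $f(H_0)^{\ot s}$ as the algebra of polynomial functions of $x_1,\dots,x_s$, each ranging over the odd space $W$. Multiplication in $f(H_0)$ corresponds to addition, and $S$ to $x\mapsto-x$.
As $\omega$ is a Hopf pairing, $\omega=\exp(-\beta)$ with $\beta$ bilinear. Write $\theta_\pm=\exp(\pm\Theta)$. The identity $\theta_{X\ot Y}=(\theta_X\ot\theta_Y)c_{Y,X}c_{X,Y}$ becomes
$$\Theta(x+y)=\Theta(x)+\Theta(y)+\beta(x,y).$$
Since $\Theta$ is even, it is a quadratic form with polarization $\beta$. Since $f(H_0)$ is cocommutative, (T2) expresses $\phi_T$ as a product of functions $\theta_\pm(\pm x_i)$ and $\omega(\pm x_i,\pm x_j)$. Hence
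$$\phi_T=\exp\Big(\sum_ib_{ii}\Theta(x_i)+\sum_{i<j}b_{ij}\beta(x_i,x_j)\Big),$$
with integers $b_{ij}$ depending only on the formula in (T2).

To identify them, use the ribbon category of $\mathbb Z_n$-graded vector spaces with braiding $\zeta^{xy}$ and twist $\zeta^{x^2}$, where $\zeta$ has odd order $n$. Its coend is the group algebra of $\mathbb Z_n$, and the same calculation applies.
It gives $\phi_T=\zeta^{\sum b_{ij}x_ix_j}$, where $b_{ji}=b_{ij}$. By (T1), $\phi_T=\zeta^{\sum a_{ij}x_ix_j}$. Since $n$ is arbitrary, $b_{ij}=a_{ij}$.

The integral $\Lambda_0$ spans the top exterior power of $W$. So $\phi_T(\Lambda_0^{\ot s})$ is the top coefficient of the exponential. As $\upsilon\neq0$, the dimension of $W$ is even, say $2d$. As $\e\Lambda_0=\e\Lambda=0$, we have $d\geq1$.
A linear substitution of determinant $1$ in $x_1,\dots,x_s$ preserves the top coefficient. Using one, we may assume that $(a_{ij})$ is a diagonal matrix over $k$. The top coefficient of $\exp(a\Theta)$ is $a^d\upsilon$, and the last formula follows.
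\end{proof}

\begin{theorem}\label{main3}
Let $\CC$ be a separated non-semisimple modular category in characteristic zero, and let $\VV$ be its fusion category. There is an integer $d\geq1$ such that, for every closed connected oriented 3-manifold $M$,
$$\tau_\CC(M)=\left\{\begin{array}{ll}
|H_1(M;\mathbb Z)|^d\,\tau_\VV(M), & \mbox{if }H_1(M;\mathbb Z)\mbox{ is finite},\\
0, & \mbox{otherwise}.
\end{array}\right.$$
This applies to the Hennings invariant of every non-semisimple factorizable ribbon Hopf algebra whose coradical is a subalgebra.
\end{theorem}

\begin{proof}
If $H_1(M;\mathbb Z)$ is infinite, then $\det(a_{ij})=0$, and $\tau_\CC(M)=0$ by Lemma \ref{l55}. Otherwise $s=\sigma_++\sigma_-$ and $|H_1(M;\mathbb Z)|=(-1)^{\sigma_-}\det(a_{ij})$.
By Lemma \ref{l55}, $\theta_\pm\Lambda=(\pm1)^d\upsilon\cdot\theta_\pm e$. In particular, $\theta_\pm e\neq0$, and
$$\tau_\CC(M)=\big((-1)^{\sigma_-}\det(a_{ij})\big)^d\,(\theta_+e)^{-\sigma_+}(\theta_-e)^{-\sigma_-}\phi_T(e^{\ot s}).$$
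By Lemma \ref{l54}, the product of the last three factors is $\tau_\VV(M)$. The final assertion is Proposition \ref{p51}.
\end{proof}

\subsection{The exponent for small quantum groups}\label{s54}
~~

We return to the setting of Section \ref{s43}. To find $d$, it is enough to consider unknots with large framing. We compute their invariants by deforming the weights.

We use weight modules over the unrolled quantum group, in which the $\ell$-th powers of the root vectors act as zero and the weights are arbitrary complex ones. Fix a logarithm of $q$, and let $\rho$ denote the half sum of the positive roots.
By \cite{GP, DGP}, these modules form a ribbon category, and restriction of the modules with weights in $Q$ to $u$ is a ribbon functor. The twist is given by a finite formula which is holomorphic in the weights.
On the Verma module $Z(\mu)$, of dimension $\ell^N$, it acts by $q^{(\mu,\mu+2(1-\ell)\rho)}$. For generic $\xi$, the modules with weights in $\xi+Q$ are semisimple, and the simple ones are the $Z(\mu)$.

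Write $F^aE^b$ for the PBW monomials, and $\top=(\ell-1,\dots,\ell-1)$. By the Shapovalov formula \cite{DK, HY}, $E^\top F^\top$ acts on the highest weight vector of $Z(\mu)$ by
$$\varsigma(\mu)=C\prod_{\alpha>0}\frac{q^{\ell(\mu+\rho,\alpha)}-q^{-\ell(\mu+\rho,\alpha)}}{q^{(\mu+\rho,\alpha)}-q^{-(\mu+\rho,\alpha)}},$$
where $C\neq0$ is a constant. Let $P(\nu)$ be the module with basis $F^aE^b1_\nu$, induced from a vector $1_\nu$ of weight $\nu$. Let $c_p(\nu)$ be the coefficient of $F^\top E^\top1_\nu$ in $\theta^p(1_\nu)$. It is a holomorphic function of $\nu$.

\begin{lemma}\label{l57}
Let $\nu\in Q$. For positive multiples $p$ of $\ell$, the number $c_p(\nu)/p^N$ does not depend on $p$.
\end{lemma}

\begin{proof}
Take $\xi$ generic. The space $\dot U=\bigoplus_{\nu'\in\xi+Q}P(\nu')$ is an algebra with idempotents $1_{\nu'}$, and $\dot U\cong\bigoplus_{\mu\in\xi+Q}\End(Z(\mu))$.
Let $t$ be the linear form on $\dot U$ which is $1$ on each $F^\top E^\top1_{\nu'}$ and $0$ on the other basis elements.

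We claim that $t$ is a trace. Commuting $E_i$ past $F^a$ produces extra terms of lower degree in the $F$'s only, and $t$ kills them. So it suffices to show that $E_iy=yE_i$ for $y$ in the positive part of $u$ of weight $(\ell-1)2\rho-\alpha_i$,
together with the analogous statement for $F_i$. This weight space is one dimensional. Choose the PBW order starting with $\alpha_i$. The Levendorskii--Soibelman relations then give
$yE_i=q^{\pm(\ell-1)(\alpha_i,2\rho-\alpha_i)}E_iy$; the lower terms vanish, since $E^\top$ is the only monomial of its weight. As $(\alpha_i,2\rho-\alpha_i)=0$, the claim follows.

Thus $t$ is a combination of the traces on the $Z(\mu)$. The element $E^\top F^\top1_\mu$ acts nontrivially only on $Z(\mu)$, where its trace is $\varsigma(\mu)$, and $t$ takes the value $1$ on it.
So the coefficient of the trace on $Z(\mu)$ is $1/\varsigma(\mu)$. Let $n(\beta)$ be the number of monomials $E^b$ of weight $\beta$. Since $\ell$ divides $p$, we obtain
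$$c_p(\nu+\xi)=q^{p(\xi,\,\xi+2\nu+2(1-\ell)\rho)}\sum_\beta\frac{n(\beta)\,q^{2p(\beta,\xi)}}{\varsigma(\nu+\beta+\xi)}.$$
Expand $\prod_{\alpha>0}(q^{(\mu+\rho,\alpha)}-q^{-(\mu+\rho,\alpha)})$ by the Weyl denominator formula, and sum over $\beta$ using the PBW basis. The sum becomes
$$\frac1C\sum_{w}(-1)^wq^{2(w\rho,\,\nu+\rho+\xi)}\prod_{\alpha>0}\frac{1}{1-q^{2(\alpha,\,w\rho+p\xi)}}\cdot\frac{1-q^{2\ell p(\alpha,\xi)}}{q^{\ell(\alpha,\xi)}-q^{-\ell(\alpha,\xi)}},$$
where $w$ runs over the Weyl group. Our assumptions on $\ell$ give $q^{2(\alpha,w\rho)}\neq1$. As $\xi\ra0$, the last fraction tends to $-p$ for each of the $N$ roots $\alpha$. All other factors have finite limits which are independent of $p$.
\end{proof}

\begin{theorem}\label{uq2}
The Hennings invariant of $u_q(\mathfrak g)$ satisfies
$$\tau_{u_q(\mathfrak g)}(M)=|H_1(M;\mathbb Z)|^N\,\tau_{\VV_0}(M)$$
for every rational homology sphere $M$. Here $N$ is the number of positive roots, and $\tau_{\VV_0}$ is the projective Witten--Reshetikhin--Turaev invariant of $\mathfrak g$ at $q$, normalized to be $1$ on $S^3$.
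\end{theorem}

\begin{proof}
Theorem \ref{main3} applies, because $u$ is pointed. By Theorem \ref{uq1}, $\VV\simeq\VV_0\boxtimes\sVec$. The invariant of $\sVec$ with the identity twist is $1$ on rational homology spheres. So it remains to show that $d=N$.

Let $T$ be the unknotted arc with framing $p$, a positive multiple of $\ell$. The twists of the simple $u$-modules are $\ell$-th roots of unity, so $\phi_T(e)=\dim x=1$. By Lemma \ref{l55}, $\phi_T(\Lambda)=\upsilon p^d$ with $\upsilon\neq0$.

On the other hand, $\Lambda$ is an integral in $u^*$, and $\phi_T(\Lambda)=\Lambda(\vartheta^p)$, where $\vartheta\in u$ is the element acting as the twist. The form $\Lambda$ vanishes on $F^aE^bK$, for $K$ grouplike, unless $a=b=\top$ \cite{Ly}.
As a left $u$-module, $u$ is the sum of the $P(\nu)$, with $\nu$ running over representatives of $Q/\ell Q$. Hence $\Lambda(\vartheta^p)$ is a linear combination of the $c_p(\nu)$ with coefficients independent of $p$.
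By Lemma \ref{l57}, it is a constant multiple of $p^N$. Therefore $d=N$.
\end{proof}

\end{document}
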